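\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\newtheorem{revision}[thm]{Revision}
\newtheorem{setup}[thm]{Set Up}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Natural boundaries for nonlinear Mahler equations}
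\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a power series with algebraic coefficients which satisfies a polynomial equation $P(z,F(z),F(z^d),\dots,F(z^{d^m}))=0$ is either an algebraic function or cannot be continued along any path to the unit circle, Theorem~\ref{I:main}. This extends Rand\'e's theorem from linear Mahler equations to equations of any order and degree, whose solutions may have infinitely many sheets. The main step holds for arbitrary complex coefficients: a solution which reaches the circle is finitely valued on the whole plane, Theorem~\ref{I:plane}. It is proved by comparing an exponential upper bound for a number of sheets with a doubly exponential lower bound. We deduce that, over $\Qbar(z)$, solutions of such equations are algebraically disjoint from convergent $D$-finite series, Corollary~\ref{I:disjoint}.
\end{abstract}

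\maketitle

\section{Introduction}

Fix an integer $d\ge 2$. Mahler's method, \cite{Mah29}, \cite{NisBook}, converts the transcendence of a function satisfying an equation in the substitution $z\mapsto z^d$ into the transcendence of its values. The functions are best understood when the equation is linear,
\begin{equation}\label{linear}
a_0(z)F(z)+a_1(z)F(z^d)+\dots+a_m(z)F(z^{d^m})=0,\qquad a_j\in\C[z],\quad a_0a_m\neq0,
\end{equation}
and there the basic analytic result is due to Rand\'e.

\begin{revision}[\cite{Ran}; see \cite{BCR} for a published proof]\label{I:rande}
A solution $F\in\C[[z]]$ of \eqref{linear} is meromorphic in the unit disc. Either it is rational, or the unit circle is its natural boundary.
\end{revision}

This contains the theorems of Nishioka, \cite[Theorem 5.1.7]{NisBook}, and B\'ezivin, \cite{Bez}, that a solution of \eqref{linear} which is algebraic, respectively $D$-finite, is rational. Mahler's original equations, however, were nonlinear. He later proposed the study of implicit ones, \cite{Mah69}, which was taken up in \cite{Nis82}. The general such equation is
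\begin{equation}\label{general}
P\bigl(z,F(z),F(z^d),\dots,F(z^{d^m})\bigr)=0,\qquad 0\neq P\in\C[z,X_0,\dots,X_m].
\end{equation}
Its solutions include the $q$-expansion of $1/j$, by the modular equation, and the generating function of unordered binary trees, Example~\ref{ex:trees}. They also include the inverse B\"ottcher coordinate $\psi$ of any algebraic germ $f(x)=x^d+\cdots$, defined by $\psi(z^d)=f(\psi(z))$. For explicit equations of order one, algebraic solutions were studied by Keiji Nishioka, \cite{Nis85}, and Zannier, \cite{Zan}. The P\'olya--Carlson theorem, \cite{Car}, gives a natural boundary for an irrational series with integer coefficients and radius of convergence $1$, but solutions of \eqref{general} often have branch points inside the disc. We know of no earlier analogue of Revision~\ref{I:rande} for \eqref{general}, even for implicit equations of order one.

Every algebraic function satisfies an equation \eqref{general}, so ``rational'' must be replaced by ``algebraic''. Similarly ``meromorphic'' must be replaced by \emph{algebroid}, meaning algebraic over the field of meromorphic functions on the domain in question. With these changes the dichotomy holds for every series with algebraic coefficients, which is the setting of Mahler's method.

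\begin{thm}[Theorem~\ref{thm:main}]\label{I:main}
Let $F\in\Qbar[[z]]$ satisfy an equation \eqref{general}. Then $F$ converges near $0$ and is algebroid on every disc $|z|<r$ with $r<1$. Either $F$ is algebraic over $\Qbar(z)$, or there is no path from $0$ to the unit circle along which $F$ can be continued analytically.
\end{thm}

In the second case the unit circle is thus a natural boundary on every sheet of $F$. Three difficulties arise which are absent for \eqref{linear}.

\begin{enumerate}
\item[(A)] Continuing \eqref{general} along a path relates one branch of $F$ to other branches. So a branch which crosses the circle need not satisfy the same equation there.
\item[(B)] To continue outwards one solves \eqref{general} for its last variable. Each step may create new branch points, and the number of sheets may grow without bound.
\item[(C)] For a solution meromorphic on the plane, the usual growth estimate bounds the Nevanlinna characteristic only by a power of $\log r$. This does not force rationality.
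\end{enumerate}

For (A), we replace the equation in \S\ref{S:sheaf} by a sheaf of fields on the half plane $\re t<0$, where $z=e^t$. This sheaf is invariant under the affine maps
\begin{equation}\label{affine}
t\longmapsto d^{\,j}t+\tau,\qquad j\in\Z,\quad \tau\in2\pi i\,\Z[1/d].
\end{equation}
Its sections which extend across $t=0$ form a difference field $K$ of finite transcendence degree.

The main difficulty is (B), and it is treated in \S\ref{S:count}. A theorem of Chatzidakis and Hrushovski, \cite{CH}, the field-theoretic counterpart of Willis' tidy subgroups, \cite{Wil}, provides a tuple $c$ which generates $K$ up to algebraic extension, and such that $c(t)$ is rational in $c(t/d^{\,\ell})$ and $c(d^nt)$ for all $\ell,n\geq1$. As in the proof of Revision~\ref{I:rande} in \cite{BCR}, we then use the invariance of a function of $z^{d^n}$ under many rotations. In our situation this makes a number of translates of $c$ proportional to $d^n$ single valued on the Riemann surface of $c(d^nt)$. Over a fixed disc that surface has at most exponentially many sheets. If $c$ had a branch point, the translates would require doubly exponentially many. So $c$ is single valued, and we obtain the following result, in which the coefficients are arbitrary.

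\begin{thm}[Theorem~\ref{thm:plane}]\label{I:plane}
Let $F\in\C[[z]]$ satisfy an equation \eqref{general}, and suppose that $F$ can be continued analytically along some path from $0$ to the unit circle. Then $F$ is a root of a non-zero polynomial whose coefficients are entire functions.
\end{thm}

Arithmetic enters only for (C). The functions $c$ are themselves solutions of equations \eqref{general}, so their denominators grow at most geometrically, \S\ref{S:formal}, and the Borel--Dwork criterion makes them rational. For transcendental coefficients we obtain only Theorem~\ref{I:plane}, and we do not decide whether such an $F$ must be algebraic.

Theorem~\ref{I:main} implies that a $D$-finite solution $F\in\Qbar[[z]]$ of \eqref{general} is algebraic, which is the nonlinear form of B\'ezivin's theorem. Because it applies to all equations \eqref{general} at once, it also gives algebraic independence.

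\begin{cor}[Corollary~\ref{cor:disjoint}]\label{I:disjoint}
Let $F_1,\dots,F_r\in\Qbar[[z]]$ be algebraically independent over $\Qbar(z)$, each satisfying an equation \eqref{general}. Then they remain algebraically independent over the field generated by all convergent series in $\Qbar[[z]]$ which are either $D$-finite or meromorphic on $\C$. In particular this holds over the field generated by all $E$-functions and $G$-functions.
\end{cor}

\section{Formal solutions}\label{S:formal}

We need a class of series which is closed under algebraic operations and under $z\mapsto z^{1/d}$, so we work with Puiseux series.

\begin{setup}\label{setup}
Let $\mathbf k$ be either $\Qbar\subset\C$ or $\C$, and put
\begin{equation}
\cP=\bigcup_{p\geq1}\mathbf k((z^{1/p})),\qquad k=\bigcup_{p\ge1}\mathbf k(z^{1/p}).
\end{equation}
The field $\cP$ is algebraically closed. The substitution $z^q\mapsto z^{dq}$ is an automorphism $\sigma$ of $\cP$, and $\sigma k=k$. We call $F\in\cP$ \emph{Mahler-algebraic} if $F,\sigma F,\sigma^2F,\dots$ are algebraically dependent over $k$. Every solution $F\in\mathbf k[[z]]$ of \eqref{general} is Mahler-algebraic, because \eqref{general} is a system of $\mathbf k$-linear equations for the coefficients of $P$.

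Given such an $F$, let $m\geq0$ be least such that $F,\dots,\sigma^mF$ are dependent over $k$. Since $\sigma k=k$, any $m$ consecutive terms of $(\sigma^nF)_{n\in\Z}$ are independent, and any $m+1$ are dependent. So the fields
\begin{equation}\label{En}
E_n=k(\sigma^nF,\dots,\sigma^{n+m-1}F),\qquad n\in\Z,
\end{equation}
all have the same algebraic closure $\Omega$ in $\cP$. We have $F\in\Omega$, $\sigma\Omega=\Omega$ and $\trdeg_k\Omega=m$. In particular every element of $\Omega$ is Mahler-algebraic.
\end{setup}

Convergence of formal solutions is a result of a familiar kind, cf.\ \cite{Bez}. We include a proof because we need it at every place of a number field.

\begin{fact}\label{fact:conv}
A Mahler-algebraic series $F\in\cP$ converges near $0$. If $\mathbf k=\Qbar$, its coefficients lie in a number field, they are integral outside a finite set of places, and $F$ has positive radius of convergence at every place.
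\end{fact}

\begin{proof}
Multiplying by a power of $z$, we may assume that $F$ has no negative exponents. With $m$ as above, the ideal of relations among $F,\dots,\sigma^mF$ over $k$ is generated by one irreducible polynomial $P$, which involves $X_0$. So $P_0:=\partial P/\partial X_0$ is not a relation. Choose $u=z^{1/p}$ such that $F\in\mathbf k[[u]]$ and, after clearing denominators, $P\in\mathbf k[u,X_0,\dots,X_m]$. Write $P[H]$ for $P(u,H,\dots,\sigma^mH)$.

Let $\nu$ be the order in $u$ of $P_0[F]$, and fix $N>\nu$. Write $F=A+u^NG$ with $A\in\mathbf k[u]$ and $G\in u\mathbf k[[u]]$. Since $d\geq2$, Taylor's formula gives
\begin{equation}\label{taylor}
0=P[A]+u^NP_0[A]\,G+u^{2N}S[G]
\end{equation}
for some $S\in\mathbf k[u,X_0,\dots,X_m]$. Moreover $P_0[A]\equiv P_0[F]\bmod u^{N+1}$, so $P_0[A]=u^\nu(b+uB)$ with $b\in\mathbf k^\times$ and $B\in\mathbf k[u]$. The last two terms of \eqref{taylor} are divisible by $u^{N+\nu+1}$, hence so is the polynomial $P[A]$. Dividing by $bu^{N+\nu}$ we obtain
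\begin{equation}\label{fixed}
G=u\,Q[G],\qquad Q\in\mathbf k[u,X_0,\dots,X_m].
\end{equation}

Let $G_n$ be the truncation of $G$ in degree at most $n$. Then $G_0=0$, and $G_n$ is the truncation of $uQ[G_{n-1}]$. So the coefficients of $G$ lie in the ring generated by those of $Q$, which gives the number field and the integrality.

Now take any absolute value, and let $M\geq1$ bound the sum of the absolute values of the coefficients of $Q$. The norm $\|\sum h_nu^n\|=\sum|h_n|M^{-n}$ is submultiplicative, and it is not increased by truncation or by $\sigma$. So $\|G_{n-1}\|\leq1$ implies $\|G_n\|\leq M^{-1}M=1$. Hence $G$ converges for $|u|<1/M$.
\end{proof}

We combine this with the criterion of Borel and Dwork.

\begin{revision}[{\cite[Theorem 3]{Dwo}, \cite[Chapter 5]{Ami}}]\label{rev:dwork}
Let $E$ be a number field, and $S$ a finite set of places containing the archimedean ones. Let $G\in E[[u]]$ have coefficients integral outside $S$. Suppose that for each $v\in S$ the series $G$ defines a meromorphic function on the disc of radius $R_v>0$ in $\C_v$, and that $\prod_{v\in S}R_v^{[E_v:\Q_v]}>1$. Then $G$ is rational.
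\end{revision}

\begin{cor}\label{cor:rational}
Let $\mathbf k=\Qbar$ and $u=z^{1/p}$. A Mahler-algebraic series in $\Qbar((u))$ which is meromorphic on the whole $u$-plane belongs to $\Qbar(u)$.
\end{cor}

\begin{proof}
Remove the pole at $0$ by multiplying by a power of $u$. By Fact~\ref{fact:conv} there is a set $S$ as in Revision~\ref{rev:dwork} with every $R_v$ positive. At the place given by $\Qbar\subset\C$, the radius may be taken as large as we wish.
\end{proof}

\section{Sheaf of a Mahler equation}\label{S:sheaf}

From now on we write $z^q=e^{qt}$. A convergent Puiseux series is then a holomorphic function on some left half plane, with a period in $2\pi i\Z$. The elements of $k$ are meromorphic on the whole $t$-plane, and $(\sigma y)(t)=y(dt)$. We put
\[
H=\{\re t<0\},\qquad D_R=\{|t|<R\}.
\]
Throughout this section and the next, $F\in\mathbf k((z))$ is Mahler-algebraic, so that $F$ has period $2\pi i$, and $m$, $E_n$, $\Omega$ are as in Set Up~\ref{setup}. If $F$ is holomorphic for $\re t<-X$, where $X>0$, then the elements of $E_n$ are meromorphic on
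\begin{equation}
H_n=\{\re t<-X/d^n\}.
\end{equation}
These half planes exhaust $H$, which allows the following definition.

\begin{defn}\label{def:sheaf}
For $t_0\in H$, let $\cK_{t_0}$ be the field of meromorphic germs at $t_0$ which are algebraic over $E_n$, where $n$ is such that $t_0\in H_n$. This does not depend on $n$, since the algebraic relations between $E_n$ and $E_{n+1}$ hold on all of $H_n$. A \emph{section} of $\cK$ is a meromorphic function all of whose germs lie in these fields.
\end{defn}

\begin{fact}\label{fact:sheaf}
The sheaf $\cK$ has the following properties.
\begin{enumerate}
\item Each stalk has transcendence degree $m$ over $k$, and $F$ is a section over $H_0$.
\item It is stable under meromorphic continuation along paths in $H$.
\item It is stable under composition with the affine maps \eqref{affine}.
\item Any finite tuple in $\cK_{t_0}$ can be continued along some path in $H$ to a tuple of germs of elements of $\Omega$. The end point of the path lies in a left half plane on which these elements converge.
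\end{enumerate}
\end{fact}

\begin{proof}
Item (1) is immediate from Set Up~\ref{setup}. For (2), choose $n$ such that the whole path lies in $H_n$. A polynomial equation over $E_n$ then persists along it.

For (3), let $a(t)=d^{\,j}t+\tau$. Composition with $a$ preserves $k$, since $e^{q\tau}$ is a root of unity for $q\in\Q$. As soon as $d^n\tau\in2\pi i\Z$ we have $(\sigma^nF)\circ a=\sigma^{n+j}F$. So for large $n$, composition with $a$ maps $E_n$ onto $E_{n+j}$.

For (4), take $n$ with $t_0\in H_n$, and consider the minimal polynomials over $E_n$ of the members of the tuple. Outside a discrete subset of $H_n$, their coefficients are holomorphic and their discriminants do not vanish. So the tuple continues along any path in $H_n$ which avoids this subset after its initial point. These polynomials split over $\Omega$, and by Fact~\ref{fact:conv} all their roots converge on a common left half plane. If the path ends there, each continued germ is the germ of one of these roots.
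\end{proof}

We now single out the sections which extend across the boundary.

\begin{defn}\label{def:K}
Let $K$ be the set of meromorphic germs at $t=0$ whose restriction to $D_\varepsilon\cap H$ is a section of $\cK$ for small $\varepsilon$.
\end{defn}

This is a field containing $k$, and $\sigma K=K$ by Fact~\ref{fact:sheaf}(3). Any finitely many of its elements are defined on a common disc, so the field they generate over $k$ embeds in a stalk of $\cK$. Hence $\trdeg_kK\leq m$. To choose generators for $K$ we use a theorem of Chatzidakis and Hrushovski, which in characteristic zero is closely related to Willis' existence theorem for tidy subgroups, \cite{Wil}.

\begin{revision}[{\cite[Theorem 1.8]{CH}, arXiv numbering}]\label{rev:CH}
Let $\sigma$ be an automorphism of a field, and $k$ a subfield with $\sigma k=k$. Let $a$ be a finite tuple such that $\sigma a$ is algebraic over $k(a)$. Then there is a finite tuple $c$ in $k(a,\sigma a,\sigma^2a,\dots)$ such that $a$ is algebraic over $k(c)$ and
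\[
\sigma^jc\in k(c,\sigma^Nc)\qquad\text{whenever }0<j<N.
\]
\end{revision}

Apply this to a transcendence basis $a$ of $K$ over $k$, and shift the conclusion by $\sigma^{-j}$. The result is as follows.

\begin{cor}\label{cor:tidy}
There is a finite tuple $c$ in $K$ such that $K$ is algebraic over $k(c)$ and
\begin{equation}\label{tidy}
c\in k(\sigma^{-\ell}c,\ \sigma^nc)\qquad\text{for all }\ell,n\geq1.
\end{equation}
\end{cor}

\section{Counting sheets}\label{S:count}

Our aim is to show that the tuple $c$ has no branch points anywhere in the plane. We first recall the relation between algebroid functions and coverings.

\begin{revision}[{\cite[\S8]{For}}]\label{rev:cover}
Let $D$ be a disc, and $\cM(D)$ its field of meromorphic functions. Let $y$ be a finite tuple of meromorphic germs at a point of $D$, algebraic over $\cM(D)$. Then $\cM(D)(y)$ is the field of meromorphic functions on a connected finite branched covering
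\[
X(y,D)\longrightarrow D,
\]
whose degree is $\deg(y,D):=[\cM(D)(y):\cM(D)]$. Continuing $y$ along a path in $D$ does not change this covering, up to isomorphism. An inclusion of such fields over $\cM(D)$ gives a map of coverings. If $D'\subset D$ is a disc containing the base point of $y$, then $X(y,D')$ is a connected component of the part of $X(y,D)$ above $D'$.
\end{revision}

The lower bound for the number of sheets will come from an elementary property of coverings of a disc.

\begin{lem}\label{lem:product}
Let $X_1,\dots,X_N$ be connected finite branched coverings of a disc $D$, whose sets of branch values are finite and pairwise disjoint. If a finite branched covering $Y\to D$ maps over $D$ to every $X_j$, then
\[
\deg Y\ \geq\ \prod_{j}\deg X_j .
\]
\end{lem}

\begin{proof}
Let $\Sigma$ be the union of the sets of branch values. Let $\Phi_j$ be the fibre of $X_j$ over a base point in $D\setminus\Sigma$. The group $\pi_1(D\setminus\Sigma)$ is generated by simple loops around the points of $\Sigma$. A loop around a branch value of $X_j$ acts trivially on $\Phi_{j'}$ for every $j'\neq j$. So the loops around the branch values of $X_j$ generate a group which is transitive on $\Phi_j$ and trivial on the other fibres.

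It follows that $\pi_1(D\setminus\Sigma)$ is transitive on $\prod_j\Phi_j$. In other words, the fibre product of the $X_j$ over $D\setminus\Sigma$ is connected. The induced map from the part of $Y$ above $D\setminus\Sigma$ to this fibre product is proper and open, hence surjective.
\end{proof}

Let $c$ be as in Corollary~\ref{cor:tidy}. Choose $\varepsilon>0$ such that $c$ is meromorphic on $D_\varepsilon$, and put
\[
\delta=[k(c,\sigma c):k(c)]<\infty .
\]
The upper bound comes from dilation.

\begin{claim}\label{claim:upper}
The tuple $c$ is algebraic over $\cM(D_R)$ for every $R$, and
\begin{equation}\label{upper}
\deg(c,D_R)\leq\delta^{\,n}\qquad\text{whenever }R\leq\varepsilon d^n,\ n\geq0.
\end{equation}
\end{claim}

\begin{proof}
Each $\sigma^{j+1}c$ has degree $\delta$ over $k(\sigma^jc)$. So $c$ has degree at most $\delta^n$ over $k(\sigma^{-n}c)$. The latter field consists of functions meromorphic on $D_{\varepsilon d^n}$.
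\end{proof}

Next we use the point $z=0$ to show that the Riemann surface of $c$ is periodic.

\begin{claim}\label{claim:period}
There are an integer $p\geq1$ and a number $\rho>0$ with the following property. For every $\omega\in2\pi ip\,\Z$, the germ $c(t-\omega)$ at $t=\omega$ is a continuation of $c$ along a path in $D_{\rho+|\omega|}$.
\end{claim}

\begin{proof}
By Fact~\ref{fact:sheaf}(4), $c$ continues along a path $\gamma$ from $0$ to a point $t_*$, where it becomes a tuple of Puiseux series converging on a left half plane which contains $t_*$. Let $2\pi ip$ be a common period of these series, and choose $\rho$ with $\gamma\subset D_\rho$.

Follow $\gamma$, and then the vertical segment from $t_*$ to $t_*+\omega$. By periodicity we arrive at the translate by $\omega$ of the germ at $t_*$. Returning along $\gamma+\omega$ therefore gives $c(t-\omega)$. The whole path lies in $D_{\rho+|\omega|}$.
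\end{proof}

We can now compare the two bounds.

\begin{fact}\label{fact:single}
The members of $c$ extend to single valued meromorphic functions on $\C$, and on a left half plane they coincide with elements of $\Omega$.
\end{fact}

\begin{proof}
The second assertion follows from the first and Fact~\ref{fact:sheaf}(4). For the first, we must show that $\deg(c,D_r)=1$ for every $r$. Suppose instead that $\deg(c,D_r)\geq2$. Put $D=D_{2r}$, and fix $\ell\geq1$ with $\varepsilon d^{\,\ell}\geq3r$. Let $B$ be the set of branch values of $X(c,D_{4r})$ which lie in the closure of $D_{3r}$. This set is finite, and it is non-empty because $D_r$ is simply connected.

Take $n\geq1$ so large that $rd^n\geq\rho$, and put
\[
Y_n=X(\sigma^nc,D),\qquad T_n=\{\tau\in2\pi ip\,d^{-n}\Z:\ |\tau|<r\}.
\]
Rescaling by $d^n$ and applying Claim~\ref{claim:upper} gives
\begin{equation}\label{Yupper}
\deg Y_n=\deg(c,D_{2rd^n})\leq\delta^{\,n+\ell}.
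\end{equation}

For $\tau\in T_n$, let $c_\tau$ be the germ $c(t-\tau)$ at $t=\tau$, and put $X_\tau=X(c_\tau,D)$. This covering is the translate by $\tau$ of $X(c,D-\tau)$, and
\[
D_r\subset D-\tau\subset D_{3r}.
\]
Consequently
\begin{equation}\label{Xtau}
\deg X_\tau\geq2,\qquad\text{and the branch values of $X_\tau$ lie in $B+\tau$.}
\end{equation}

We next show that $Y_n$ maps to $X_\tau$ over $D$. Put $\omega=d^n\tau\in2\pi ip\,\Z$, and consider the germ at $t=\tau$ of
\[
y_\tau(t)=(\sigma^nc)(t-\tau)=c(d^nt-\omega).
\]
Since $\rho+|\omega|\leq2rd^n$, Claim~\ref{claim:period}, rescaled by $d^{-n}$, shows that $y_\tau$ is a continuation of $\sigma^nc$ along a path in $D$. So $X(y_\tau,D)$ is isomorphic to $Y_n$. Now translate \eqref{tidy} by $\tau$. The translates of elements of $k$ are meromorphic on $\C$. The tuple $(\sigma^{-\ell}c)(t-\tau)$ is meromorphic on $D$, by the choice of $\ell$. Therefore
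\begin{equation}
c_\tau\in\cM(D)(y_\tau),
\end{equation}
and this gives the required map $Y_n\to X_\tau$.

Finally, for a given $\tau$ there are at most $|B|^2$ values of $\tau'$ such that $B+\tau'$ meets $B+\tau$. So we may choose successively $\tau_1,\dots,\tau_N\in T_n$ for which the sets $B+\tau_j$ are pairwise disjoint, with
\begin{equation}\label{Nlower}
N\geq\frac{|T_n|}{|B|^2}\geq\frac1{|B|^2}\Bigl(\frac{r\,d^n}{\pi p}-1\Bigr).
\end{equation}
By Lemma~\ref{lem:product}, \eqref{Xtau} and \eqref{Yupper},
\begin{equation}
2^N\leq\deg Y_n\leq\delta^{\,n+\ell}.
\end{equation}
None of $r,p,\ell,\delta,B$ depends on $n$, so this contradicts \eqref{Nlower} for large $n$.
\end{proof}

\begin{rmk}
The choice of generators matters. If $y\in K$ is holomorphic at $0$ and $\alpha\in\mathbf k$ differs from $y(0)$, then $\sqrt{y-\alpha}$ also lies in $K$, and in general it is branched. Claims~\ref{claim:upper} and \ref{claim:period} hold for any finite tuple over which $K$ is algebraic. It is \eqref{tidy} which places all the translates $c_\tau$ on the one surface $Y_n$.
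\end{rmk}

\section{The Continuation Theorem}

It remains to return from $c$ to $F$. Say that a convergent Puiseux series \emph{reaches the circle} if, as a function of $t$, it can be continued analytically from a left half plane along some path to a point of the imaginary axis. A power series which can be continued along a path from $z=0$ to the unit circle has this property: perturb the path so that it does not return to $0$, and take logarithms.

\begin{thm}\label{thm:plane}
Let $F\in\mathbf k((z))$ be Mahler-algebraic, and suppose that it reaches the circle. Then there are $p\geq1$ and finitely many Mahler-algebraic series in $\mathbf k((u))$, $u=z^{1/p}$, which are meromorphic on the whole $u$-plane, such that $F$ is algebraic over the field they generate over $\mathbf k(u)$. In particular $F$ is a root of a non-zero polynomial whose coefficients are entire functions of $z$.
\end{thm}

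\begin{proof}
Stop the path at its first point $t_1$ on the imaginary axis. Continuation gives a holomorphic function $\varphi$ on a disc $U$ centred at $t_1$. The half disc $U\cap H$ is connected, so by Fact~\ref{fact:sheaf}(1),(2) the restriction of $\varphi$ to it is a section of $\cK$. Since $\Z[1/d]$ is dense in $\mathbb R$, we may choose $\tau\in U\cap2\pi i\,\Z[1/d]$. Then $\varphi(t+\tau)\in K$ by Fact~\ref{fact:sheaf}(3).

Let $c$ be as in Corollary~\ref{cor:tidy}, and put $c'(t)=c(t-\tau)$. Translation by $\tau$ preserves $k$, so $\varphi$ is algebraic over $k(c')$. By Fact~\ref{fact:single} this field consists of functions meromorphic on $\C$. We may therefore continue an equation for $\varphi$ back along the path, and find that $F$ is algebraic over $k(c')$.

On a left half plane the members of $c$ are elements of $\Omega$. The members of $c'$ are obtained from them by multiplying the coefficients by roots of unity, so they lie in $\cP$. They are sections of $\cK$ by Fact~\ref{fact:sheaf}(3), so they too lie in $\Omega$, and are Mahler-algebraic. Choose $p$ such that they belong to $\mathbf k((u))$, with $u=e^{t/p}$. They are meromorphic on the $t$-plane with period $2\pi ip$, hence meromorphic for $u\neq0$. At $u=0$ they are convergent Laurent series. Since $k$ is algebraic over $\mathbf k(u)$, this proves the first assertion.

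The field of meromorphic functions on the $u$-plane has degree $p$ over that of the $z$-plane. Every meromorphic function on the plane is a quotient of entire functions. The last assertion follows.
\end{proof}

For algebraic coefficients, the results of \S\ref{S:formal} complete the argument.

\begin{thm}\label{thm:main}
Let $\mathbf k=\Qbar$. A Mahler-algebraic series $F\in\cP$ which reaches the circle is algebraic over $\Qbar(z)$. Moreover, every Mahler-algebraic $F\in\Qbar[[z]]$ is algebroid on each disc $|z|<r$ with $r<1$.
\end{thm}

\begin{proof}
For any integer $N\geq1$, the substitution $z\mapsto z^N$ commutes with $\sigma$, preserves $k$, and preserves the property of reaching the circle. So we may assume that $F\in\Qbar((z))$. By Corollary~\ref{cor:rational}, the series provided by Theorem~\ref{thm:plane} belong to $\Qbar(u)$. Hence $F$ is algebraic.

For the second assertion, $F$ is algebraic over $\Qbar(z,\sigma^nF,\dots,\sigma^{n+m-1}F)$ for every $n\geq0$, by Set Up~\ref{setup}. For large $n$ these series converge on $|z|<r$, by Fact~\ref{fact:conv}.
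\end{proof}

Here is a classical series to which neither Rand\'e's theorem nor that of P\'olya and Carlson applies.

\begin{example}\label{ex:trees}
The generating function $W=z+z^2+z^3+2z^4+\cdots$ of unordered binary trees, counted by leaves, satisfies
\[
W(z)=z+\tfrac12\bigl(W(z)^2+W(z^2)\bigr).
\]
Let $R>0$ be its radius of convergence. For $0<x<\min(R,1)$ we have $W(x)\geq x+\frac12W(x)^2$, which forces $x\leq\frac12$. So $R\leq\frac12$. The equation shows that $W$ is bounded on $|z|<R$. If $W$ were algebraic, it would therefore have a branch value of modulus $R$.

Since $W(z^2)\in\C(z,W(z))$, the curve of $W$ would map onto itself over $z\mapsto z^2$. So one of the square roots of any branch value $b\neq0,\infty$ would again be a branch value. This gives branch values of modulus $R^{1/2^n}$ for all $n$, which is impossible. Hence $W$ is transcendental, and by Theorem~\ref{thm:main} none of its branches extends to any point of the unit circle.
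\end{example}

For the application to algebraic independence, take $\mathbf k=\Qbar$. Let $\cE\subset\cP$ be the set of convergent series which can be continued analytically along all but countably many horizontal lines of the $t$-plane, that is, along all but countably many rays from $z=0$. It contains every convergent series in $\Qbar[[z]]$ which is $D$-finite or meromorphic on $\C$.

\begin{cor}\label{cor:disjoint}
The set $\cE$ is an algebraically closed field containing $k$. Mahler-algebraic elements of $\cP$ which are algebraically independent over $k$ remain so over $\cE$.
\end{cor}

\begin{proof}
The points which a given element of $\cE$ reaches by horizontal continuation form a connected open set. If the element is non-zero, it has only countably many zeros there. So $\cE$ is a field. A root in $\cP$ of an irreducible monic polynomial over $\cE$ is convergent, by Puiseux's theorem. It continues along every horizontal line on which the coefficients continue and the discriminant does not vanish. So $\cE$ is algebraically closed. Clearly $k\subset\cE$ and $\sigma\cE=\cE$.

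Given finitely many independent Mahler-algebraic series, let $\Omega'$ be the algebraic closure in $\cP$ of the compositum of their fields $\Omega$. It has finite transcendence degree $s$ over $k$, and $\sigma\Omega'=\Omega'$. Extend the given series to a transcendence basis $a$ of $\Omega'$ over $k$. Let $V\subset\mathbb A^s$ be the irreducible variety over $\cE$ with generic point $a$. Let $b$ be a finite tuple in $\cE$ generating its smallest field of definition. Then the conjugate variety $V^\sigma$ has generic point $\sigma a$ over $\cE$, and its smallest field of definition is generated by $\sigma b$.

Both $k(a)$ and $k(\sigma a)$ have algebraic closure $\Omega'$. Therefore
\begin{equation}\label{locus}
\trdeg_{k(b)}k(b,\sigma a)=\trdeg_{k(b)}k(b,a)=\dim V=\dim V^\sigma .
\end{equation}
So $V^\sigma$ is an irreducible component of the variety cut out by the relations of $\sigma a$ over $k(b)$. In particular it is defined over the algebraic closure of $k(b)$. Hence $\sigma b$, and by induction every $\sigma^nb$ with $n\geq0$, is algebraic over $k(b)$.

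The members of $b$ are thus Mahler-algebraic. They lie in $\cE$, so they reach the circle, and by Theorem~\ref{thm:main} they are algebraic over $k$. Now \eqref{locus} gives $\dim V=s$, which says that $a$ is algebraically independent over $\cE$.
\end{proof}

\end{document}
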